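# ON DECIDING STABILITY OF MARKOVIAN AND DETERMINISTIC QUEUEING NETWORKS WITH INFINITE BUFFERS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A queueing network is stable if jobs do not accumulate in it without bound. Gamarnik and Katz proved that stability under a static buffer priority policy is undecidable for deterministic networks started from a given state, provided that finite buffers and zero service times are allowed. They conjectured that these two devices are unnecessary.

We prove their conjecture and extend it to stochastic networks. We construct one re-entrant line with infinite buffers, and one buffer priority policy, for which no algorithm can decide stability from the mean service times. All service times are positive and all load factors are less than one. With Poisson arrivals and exponential service times, positive recurrence of this line is $\Sigma^0_2$-complete. With deterministic arrivals and services, both stability from a given state and stability from all states are undecidable. The results hold with and without preemption.

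## 1. Introduction

The first question about a queueing network is whether it can keep up with its input. For networks with one class of jobs per server, the load factors give the answer. Kumar and Seidman [11], Lu and Kumar [12] and Rybko and Stolyar [14] discovered that a multiclass network can be unstable although every load factor is below one. Dai [5] and Stolyar [16] then showed that stability of a fluid model is sufficient for stability of the network. This method settles many cases, including first-buffer-first-served and last-buffer-first-served re-entrant lines [7]. It does not give a characterization. A stable network may have an unstable fluid model [4], and stability may depend on the distributions and on preemption [6].

Gamarnik [8] proposed that an effective characterization is impossible, and proved this for a class of generalized priority policies. Gamarnik and Katz [9] obtained the corresponding theorem for nonpreemptive static buffer priority policies. To our knowledge, theirs is the strongest earlier result for these policies. Their network is deterministic, relies on exactly timed arrivals, discards jobs at full buffers and serves some classes in zero time. Its size grows with the simulated machine, and its initial state is prescribed. They conjectured that undecidability persists with infinite buffers and positive service times.

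In this paper all of these restrictions are removed. Our main result applies to the standard Markovian model, in which stability means positive recurrence, and also to the deterministic model of the conjecture. The network is a single fixed re-entrant line, and only its service times vary. In the Markovian case we determine the exact degree of unsolvability. One consequence is that no family of mechanically checkable certificates, such as a class of Lyapunov functions, can cover all stable instances. The same is true of the unstable instances.

The proof draws on several earlier ideas. Reductions from counter machines to stability problems appear in [3, 8, 9]. Gamarnik and Katz [10] simulated a counter machine by a noiseless Skorokhod problem. Our intermediate device is also a Skorokhod problem. Its coordinates reach the boundary in turn, as in the clock of [10] and the spiralling example of Bernard and El Kharroubi [2]. It tolerates noise because its scale grows faster than the precision it needs. Baeumer and Kresin [1] recently used that principle to prove that stationarity of Hawkes processes with inhibition is undecidable. Finally, the outer loop of our network is a nearly critical Lu–Kumar network [12].

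The new ingredients are a noise-tolerant simulation with a nonnegative reflection matrix, its realization by a line that loses no jobs, and a restart mechanism. The restart erases the computation in every cycle of the outer loop, and this is what allows us to treat arbitrary initial states.

Section 2 defines the model and states the main result. Section 3 introduces counter machines and their simulation by a Skorokhod problem. Section 4 describes the network. Section 5 gives a sketch of the proof, then the details and the load factors. Section 6 lists open questions.

## 2. Model description and the main result

### 2.1. Re-entrant lines and static buffer priority policies

A *re-entrant line* is a multiclass network in which every job visits the same finite list of classes, in order, and then leaves. Each class $k$ belongs to one server, has an infinite buffer and has mean service time $m_k>0$. Jobs of one class are served in order of arrival. We write $Q_k(t)$ for the number of class $k$ jobs at time $t$. If the mean interarrival time is $\Lambda$, the load factor of a server $S$ is $\rho_S=\sum_{k\in S}m_k/\Lambda$.

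A *static buffer priority policy* orders the classes of each server. A server never idles while it has a job. Under the *nonpreemptive* discipline, a free server takes a job from its highest nonempty class and finishes it. Under the *preemptive* discipline, it always works on its highest nonempty class, and interrupted services are later resumed. Simultaneous arrivals and completions are all registered before any server chooses a job.

In the *deterministic model*, interarrival and service times equal their means. A state records the queue lengths, the classes in service and the residual times. A vector $Q(0)$ specifies the state in which all services and the interarrival time start afresh.

In the *Markovian model*, interarrival and service times are independent and exponential. The queue lengths and the classes in service form a countable Markov chain, whose empty state can be reached from every state.

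In both models, $|x|$ denotes the number of jobs in the state $x$.

**Definition 1.** A deterministic network is *stable from a state* if $\sup_t\sum_kQ_k(t)<\infty$ when it starts there. It is *stable* if it is stable from every state. A Markovian network is *stable* if its empty state is positive recurrent.

### 2.2. The main result

A set is $\Sigma^0_2$ if it has the form $\{y:\exists a\,\forall b\ P(y,a,b)\}$ with $P$ decidable. It is *$\Sigma^0_2$-complete* if, in addition, every $\Sigma^0_2$ set is its preimage under a computable map. Neither such a set nor its complement is recursively enumerable.

**Theorem 1.** *There exist a re-entrant line with infinite buffers and unit arrival rate, and a static buffer priority policy, with the following properties under either discipline. Let the input $m$ range over the vectors of positive rational mean service times for which $\rho_S<1$ at every server.*

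*(a) In the Markovian model, the set of stable $m$ is $\Sigma^0_2$-complete, and so is undecidable. Undecidability persists under the promise that either the network is stable or the number of jobs tends to infinity almost surely.*

*(b) In the deterministic model, neither the set of stable $m$ nor its complement is recursively enumerable. Moreover, no algorithm decides, given $m$ and $Q(0)$, whether the network is stable from $Q(0)$.*

The last assertion, in the nonpreemptive case, is the conjecture of [9].

## 3. Counter machines, the Skorokhod problem and undecidability

### 3.1. Counter machines with output

A counter machine has a finite set of states and two counters with values in $\mathbb Z_+$. The *label* of a configuration $(q,c_1,c_2)$ is $(q,1\{c_1>0\},1\{c_2>0\})$. A function $\Gamma$ assigns to each label a triple $(q',\Delta_1,\Delta_2)$ with $\Delta_a\in\{-1,0,1\}$, and the next configuration is $(q',c_1+\Delta_1,c_2+\Delta_2)$. A zero counter is never decremented, and the machine runs forever. Each state $q$ carries an output bit $\omega(q)$. We write $\omega_r$ for the output after $r$ steps.

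By a *program* we mean a Turing machine that starts on a blank tape, runs forever and has an output bit attached to each state, the first output being 1.

**Theorem 2** (Minsky [13], Chapter 14). *There are a counter machine and a computable map from programs to its initial configurations with the following property. The output sequence of the counter machine is that of the program, with each term repeated a finite, positive number of times.*

This is Minsky's step-by-step simulation, applied to a universal Turing machine that keeps the current output bit in its finite control. We fix this counter machine for the rest of the paper.

### 3.2. A Skorokhod problem that tolerates noise

Let $R$ be a nonnegative $d\times d$ matrix with unit diagonal, let $z\in\mathbb R^d_+$, and let $\tau\ge2$.

**Definition 2.** An *approximate solution* on $[0,H]$ is a continuous, coordinatewise nondecreasing function $Y:[0,H]\to\mathbb R^d$ with $Y(0)=0$ such that the functions

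$$X_i(t)=(1+z_i)\min(t,\tau)-t+\sum_{j=1}^dR_{ij}Y_j(t),\qquad E(t)=\max(t,\tau)^{3/4}\tag{1}$$

satisfy two conditions for every $i$. First, $X_i\ge-E$. Second, $Y_i$ is constant on every interval on which $X_i>E$.

Throughout the paper, $G=2^{12}$.

**Proposition 1.** *There are a nonnegative rational matrix $R$ with unit diagonal and a coordinate $\star$ with the following property. From any initial configuration one can compute a rational $z\ge0$ and an integer $\tau_0$ such that, for $\tau\ge\tau_0$, every approximate solution on $[0,H]$ satisfies*

$$Y_\star(H)\le\tau+2\tau\sum_{r:\ \omega_r=1,\ G^{r-1}\le H}G^r,\tag{2}$$

$$Y_\star(H)\ge\tfrac12\tau G^r\quad\text{whenever }\omega_r=1,\ 5\mid r\text{ and }\tau G^{r+1}\le H.\tag{3}$$

We first construct $R$. For each $k\in\mathbb Z/5\mathbb Z$ there is a *data coordinate* $\delta_k$ and a *layer* of *control coordinates* $(k,a,\lambda)$, where $a\in\{0,1,2,3\}$. The entry $\lambda$ is a label if $a=0$, an element of $\{-1,0,1\}$ if $a\in\{1,2\}$, and a bit if $a=3$. We put $\star=(3,3,1)$.

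Call $R_{li}-1$ the *speed of $l$ under $i$*. All speeds are zero except those listed below.

1. Under $\delta_k$, layer $k$ has speed $1$ and layer $k+1$ has speed $-1$.
2. Under $(k,a,\lambda)$, the coordinate $\delta_k$ has speed $-1$. The coordinate $\delta_{k-1}$ has speed $G$ if $a\in\{0,3\}$, and speed $G4^{-\lambda}$ if $a\in\{1,2\}$.
3. Let $\lambda$ be a label with state $q$, let $\Gamma(\lambda)=(q',\lambda_1,\lambda_2)$ and put $\lambda_3=\omega(q)$. Under $(k,0,\lambda)$:
   - for $a=1,2,3$, the coordinate $(k+a,a,\lambda_a)$ has speed $1$ and the rest of layer $k+a$ has speed $2$;
   - each of the four coordinates $(k+4,0,(q',b_1,b_2))$ has speed $2-(b_1+b_2)/2$, and the rest of layer $k+4$ has speed $3$.
4. Under $(k,a,\lambda)$ with $a\in\{1,2\}$, each coordinate of the form $(k+4-a,0,(\cdot,b_1,b_2))$ has speed $b_a4^{-\lambda}$.

No speed is below $-1$, and each coordinate has speed zero under itself. Thus $R$ is nonnegative and has unit diagonal.

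We next describe the noiseless dynamics. A *position* consists of a *leader* $i$, a *predecessor* $j$ and a vector $\xi$ of *levels*. We require $R_{ij}=0$, $R_{ji}\ge1$ and $\xi_i=\xi_j=0$, with all other levels positive. In a *move*, the levels change at their speeds under $i$ until a positive level reaches zero. That coordinate becomes the leader, and $i$ becomes the predecessor.

A position *encodes* the configuration $(q,c_1,c_2)$ *at scale $U$ and offset $k$* if the following hold, with the convention $c_0=c_3=0$.

- The leader is $(k,0,\lambda)$, where $\lambda$ is the label of the configuration, and the predecessor is $\delta_{k-1}$.
- For $0\le a\le3$, the level of $\delta_{k+a}$ is $x_a=\eta_a4^{-c_a}U$, with *weight* $\eta_a\in[0.9,1.1]$.
- All control levels except that of the leader lie in $[U/(16G),U/20]$.

**Lemma 1.** *From such a position, each of the next eight moves ends in a position. With $\lambda_a$ as in rule 3, the leaders of these moves are*

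$$(k,0,\lambda),\ \delta_k,\ (k+1,1,\lambda_1),\ \delta_{k+1},\ (k+2,2,\lambda_2),\ \delta_{k+2},\ (k+3,3,\lambda_3),\ \delta_{k+3}.$$

*The final position encodes the next configuration at scale $GU$ and offset $k+4$, with the same weights. Its nonzero control levels lie in $[U/9,7U]$.*

*The odd-numbered moves last $x_0,x_1,x_2,x_3$, and no move lasts more than $3U$. In all nine positions, every nonzero level is at least $4^{-\max(c_1,c_2)}U/(16G)$.*

**Proof.** Initially, every control level is at most $x_0/16$. The first move lasts $x_0$. After it, for $a=1,2,3$, the level of $(k+a,a,\lambda_a)$ lies in $[x_0,17x_0/16]$, and the other levels of its layer lie in $[2x_0,33x_0/16]$. This layer does not change again until $\delta_{k+a-1}$ leads. Then $(k+a,a,\lambda_a)$ reaches zero first, leaving the others in $[15x_0/16,17x_0/16]$.

Under a control coordinate of layer $k+a$, only $\delta_{k+a}$ decreases. This gives the list of leaders and the durations $x_a$. By rule 2, $\delta_{k+a-1}$ ends at level $\eta_a4^{-c'_a}GU$, where $c'_1,c'_2$ are the new counters and $c'_0=c'_3=0$.

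Consider layer $k+4$ just before the last move. By rules 3 and 4, the coordinate $(k+4,0,(q',b_1,b_2))$ has gained

$$x_0+\psi_1(b_1)+\psi_2(b_2),\qquad\text{where }\psi_a(0)=x_0/2,\quad\psi_a(1)=\eta_a4^{-c'_a}U.$$

If $c'_a=0$, then $3x_0/4\le\psi_a(1)\le5x_0/4$. If $c'_a>0$, then $\psi_a(1)\le5x_0/16$. Hence the choice $b_a=1\{c'_a>0\}$ minimizes the gain, by a margin of at least $3x_0/16$, and the minimum lies in $[x_0,2x_0]$. The remaining coordinates of the layer have gained between $3x_0$ and $11x_0/2$. So the coordinate carrying the correct new label reaches zero first, after a time in $[x_0,33x_0/16]$. The rest of its layer ends in $[x_0/8,6x_0]$.

Finally, for $0\le a\le3$, layer $k+a$ gains the duration of the move led by $\delta_{k+a}$, and so ends in $[x_0,4x_0]$. The remaining assertions follow from these bounds and $0.9U\le x_0\le1.1U$. □

Let $\bar R\ge2$ be the largest entry of $R$, and put $C=15\bar R^2$. For vectors, $|\cdot|_\infty$ is the maximum norm.

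**Lemma 2.** *Suppose a move of duration $L$ leads from the position $(i,j,\xi)$ to the position $(i',i,\xi')$, and all nonzero levels of both are at least $C\varepsilon$. Let $Y$ be an approximate solution on $[0,H]$. Let $t_0\in[\tau,H]$ satisfy $|X(t_0)-\xi|_\infty\le\varepsilon$ and $E(t_0+2L)\le\varepsilon$. Let $t_1$ be the first time after $t_0$ at which $X_l\le E$ for some $l\notin\{i,j\}$, or $H$ if there is none.*

*Then $t_1-t_0\le L+C\varepsilon$. On $[t_0,t_1]$, $Y_i$ increases by $t_1-t_0$ up to an error of $2\varepsilon$, $Y_j$ increases by at most $4\varepsilon$, and the other coordinates of $Y$ are constant. If $t_1<H$, then also*

$$|t_1-t_0-L|\le C\varepsilon,\qquad|X(t_1)-\xi'|_\infty\le C\varepsilon,\qquad|X_i(t_1)|,\ |X_{i'}(t_1)|\le E(t_1).$$

**Proof.** Take $t_0\le t\le\min(t_1,t_0+2L)$, and write $y_l=Y_l(t)-Y_l(t_0)$. Only $y_i$ and $y_j$ can be nonzero. Since $R_{ij}=0$,

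$$X_i(t)=X_i(t_0)-(t-t_0)+y_i.$$

Thus $X_i$ decreases at unit rate while it exceeds the nondecreasing function $E$. It follows that $|X_i(t)|\le\varepsilon$, and that $|X_i(t)|\le E(t)$ once $t\ge t_0+\varepsilon$. In particular, $|y_i-(t-t_0)|\le2\varepsilon$.

Since $R_{ji}\ge1$, we get $X_j(t)\ge y_j-3\varepsilon$. As $Y_j$ cannot increase while $X_j>\varepsilon$, this gives $y_j\le4\varepsilon$. Therefore

$$|X_l(t)-\xi_l-(R_{li}-1)(t-t_0)|\le7\bar R\varepsilon\quad\text{for all }l.\tag{4}$$

We have $R_{i'i}=0$, $\xi_{i'}=L$ and $X_{i'}(t)>0$. So (4) gives $t-t_0\le L+7\bar R\varepsilon<2L$. The estimates therefore hold on all of $[t_0,t_1]$.

Now let $l\notin\{i,j,i'\}$. The noiseless level of $l$ is at least $C\varepsilon$ throughout the move, and its speed is at least $-1$. Hence $X_l(t)\ge(C-14\bar R)\varepsilon>\varepsilon$. If $t_1<H$, we must therefore have $X_{i'}(t_1)=E(t_1)$. Then (4) yields $|t_1-t_0-L|\le8\bar R\varepsilon$. In particular $t_1\ge t_0+\varepsilon$, and the remaining claims follow. □

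**Proof of Proposition 1.** Let $z$ be the level vector encoding the initial configuration at scale 1 and offset 0, with all weights 1 and all nonzero control levels $1/20$. Let $c$ be one more than the larger initial counter. Put

$$U_r=\tau G^r,\qquad\varepsilon_r=16d\bar R\,U_r^{3/4}.$$

Since $G^{1/4}=8$, we can compute $\tau_0\ge2$ such that $\tau\ge\tau_0$ implies

$$C^8\varepsilon_r\le2^{-r}\,4^{-c-r}\,U_r/(100G)\quad\text{for all }r\ge0.\tag{5}$$

On $[0,\tau]$ we have $X_i\ge Y_i$, and hence $Y_i\le\tau^{3/4}$. This settles the case $H\le\tau$. Otherwise it gives $|X(\tau)-\tau z|_\infty\le\varepsilon_0$.

We divide $[\tau,H]$ into *rounds* $r=0,1,\dots$, the last of which may be cut short by $H$. We claim that round $r$ begins at a time in $[G^{r-1},U_r]$, with $X$ within $\varepsilon_r$ of a position encoding the $r$th configuration at scale $U_r$ and offset $4r$. We also claim that the weights of this position are within $(1-2^{-r})/50$ of 1. Both claims hold for $r=0$.

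Assume them for $r$. Apply Lemma 2 to the eight moves of Lemma 1, with $\varepsilon=\varepsilon_r,C\varepsilon_r,\dots,C^7\varepsilon_r$. The hypothesis on the levels follows from (5). The hypothesis on $E$ holds because all times involved are at most $32U_r$.

If the round is completed before $H$, it ends at a time in $[U_r/2,26U_r]$, with $X$ within $C^8\varepsilon_r$ of the final position of Lemma 1. Define the next position by taking this value of $X$ and setting the leader and predecessor coordinates to zero. By Lemma 2, this changes $X$ by at most $\varepsilon_r$. By (5), each weight has changed by at most $2^{-r}/100$, and the nonzero control levels lie in $[U_r/16,GU_r/20]$. This proves the claims for $r+1$.

The coordinate $\star$ is a leader or predecessor in round $r$ exactly when $\omega_r=1$ and $4r+3\equiv3\pmod5$, that is, $5\mid r$. In such a round, Lemma 2 shows that $Y_\star$ gains at most $2U_r$, and at least $U_r/2$ if the round is completed. In every other round it is constant. This proves (2) and (3). □

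## 4. Description of the queueing network corresponding to a counter machine

Fix an initial configuration. Take $R,z,\tau_0$ from Proposition 1, and number the coordinates $1,\dots,d$. Every job follows the route

$$g\ \to\ h\ \to\ \text{block }1\ \to\cdots\to\ \text{block }d+1\ \to\ e\ \to\ h'\ \to\ f\ \to\ s.$$

The classes from $h$ to $h'$, inclusive, are called *inner*. The blocks and the class $e$ form the subnetwork that computes. The classes $g,h,h',f,s$ form the main network. In the tables, a smaller number means a higher priority.

### 4.1. The description of the subnetwork

For $1\le i\le d$, put

$$R_{i,d+1}=\frac{1+z_i}2,\qquad\kappa_i=\frac12+\sum_{j\le d+1,\ j\ne i}R_{ij},\qquad\nu_i=2\kappa_i\nu_{i-1},$$

where $\nu_0=1/2$. Also put $\nu_{d+1}=2\nu_d$.

Block $j\le d$ begins with the classes $u_j,v_j$, and block $d+1$ begins with the class $v_{d+1}$. Each block $j$ continues with classes $w_{ji}$, in increasing order of $i$. There is one such class for each $i\le d$ with $i\ne j$ and $R_{ij}>0$.

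*Table 1. Servers and classes in the subnetwork*

| Server | Class | Priority | Mean service time |
|---|---|---|---|
| $S_{3i}$, $i\le d$ | $w_{ji}$ | $j$ | $\nu_jR_{ij}/\kappa_i$ |
| $S_{3i}$, $i\le d$ | $u_i$ | $d+2$ | $\nu_i/\kappa_i=2\nu_{i-1}$ |
| $S_{4i}$, $i\le d$ | $v_i$ | 1 | $\nu_i$ |
| $S_{4\star}$ | $e$ | 2 | $\nu_{d+1}$ |
| $S_5$ | $v_{d+1}$ | 2 | $\nu_{d+1}$ |

### 4.2. The description of the main network

*Table 2. Servers and classes in the main network*

| Server | Class | Priority | Mean service time |
|---|---|---|---|
| $S_1$ | $f$ | 1 | $m_f$ |
| $S_1$ | $g$ | 2 | $m_g$ |
| $S_2$ | $h$ | 1 | $1/1000$ |
| $S_2$ | $h'$ | 2 | $1/1000$ |
| $S_5$ | $s$ | 1 | $K$ |

The servers, classes and priorities do not depend on the initial configuration. The remaining parameters are chosen in the following order.

1. Let $C_0$ be the sum of the inner mean service times. Put
$$C_1=2+3C_0,\qquad p=\frac1{2000C_1},\qquad m_g=\frac p6\Big(\sum_{k\text{ inner}}m_k^{-1}\Big)^{-1}.$$

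2. For $k=g$ and for each inner $k$, consider a Poisson process of rate $1/m_k$. Choose an integer $\beta\ge1$ such that, with probability at least $1-p/6$, all of them stay within
$$\varphi(t)=\beta+t^{3/5}$$
of their means for all $t$. Such a $\beta$ is computable, since Kolmogorov's inequality bounds the failure probability by
$$\sum_km_k^{-1}\Big(\beta^{-2}+\sum_{j\ge0}2^{j+1}(\beta+2^{3j/5})^{-2}\Big).$$

3. Lemma 5 below supplies a constant $C_2$, computable from $R$ and $z$ alone. Choose an integer $\tau_1\ge\tau_0$ with $C_2\varphi(t)\le\frac12\max(t,\tau_1)^{3/4}$ for all $t\ge0$. Put $K=6\tau_1/p$.

4. Put
$$\gamma=\frac{m_h}{10G^6m_e},\qquad m_f=100\Big(K+\frac{C_1}\gamma\Big),\qquad\Lambda=m_f+\frac1{100}.$$

The mean interarrival time is $\Lambda$. All parameters are positive rationals computable from the initial configuration. Dividing all times by $\Lambda$ gives unit arrival rate without affecting stability. We keep the present units in the proof.

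## 5. Proof of Theorem 1

The load condition is checked in Section 5.2. The rest of Theorem 1 is a consequence of the following result.

**Theorem 3.** *Under either discipline, the network of Section 4 has the following properties.*

*(a) If $\omega_r=1$ for all large $r$, it is stable in both models.*

*(b) If $\omega_r=0$ for all large $r$, the deterministic network is unstable from some $Q(0)$. In the Markovian network, the number of jobs tends to infinity almost surely from every state.*

*(c) If, for infinitely many $r$, the output is 0 at all steps from $r$ to $2^{r^2}$, the Markovian network is not stable.*

**Proof of Theorem 1.** Given a Turing machine, consider two programs. After its initial output, the first outputs 0 until the machine halts and 1 afterwards. The second outputs 1 until the machine halts and 0 afterwards. By Theorems 2 and 3, the first network is stable exactly when the machine halts, and the second exactly when it does not.

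This proves the first assertion of (b) and the promise version of (a). Suppose stability from a given $Q(0)$ were decidable. Searching the first network for an unstable $Q(0)$ would then recognize the nonhalting machines, which is impossible.

In the Markovian model, the mean return time to the empty state is a computable series of nonnegative rationals, indexed by finite paths of the jump chain. It is finite exactly when some integer bounds all partial sums. Stability is therefore $\Sigma^0_2$.

For hardness we use the fact that finiteness of a recursively enumerable set is $\Sigma^0_2$-complete [15]. Given such a set, let a program enumerate it while outputting 1. On finding the $j$th new element, the program changes its output to 0. It then computes the step $r$ at which the counter machine simulating this very program changes its output from 1 to 0 for the $j$th time. The recursion theorem [15] allows this self-reference, effectively in the given set. The search terminates because the program has already made that change. The program then waits $2^{r^2}$ steps, restores the output 1 and continues.

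If the set is finite, Theorem 3(a) applies. If it is infinite, Theorem 3(c) applies. □

**Proof sketch of Theorem 3.** While $S_1$ serves the slow class $f$, new jobs collect in $g$ and the inner classes empty. When $f$ empties, a batch of about $n$ jobs is released. The last job to leave $f$ enters $s$ and interrupts $v_{d+1}$. This interruption produces the term $(1+z_i)\min(t,\tau)$ in (1).

For the next $n/2$ time units, the queues $v_i$ follow the Skorokhod problem. They simulate on the order of $\log n$ steps of the counter machine, starting from its initial configuration. Jobs can pass through $e$ only when $Y_\star$ increases. If the output is 0, they are held back and $S_1$ loses about $n/2$ units of time. If the output is 1, they soon reach $f$ and $S_1$ loses at most about $6n/1000$. The spare capacity of $S_1$ is about $n/100$ per batch. So the next batch is larger in the first case and smaller in the second. □

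We now make this precise. Let $A(t)$ count external arrivals, let $T_k(t)$ be the time devoted to class $k$, and let $D_k(t)$ count its departures. Then $D_k(t)=N_k(T_k(t))$, where the *clock* $N_k$ counts completions as a function of service received.

In the Markovian model, $A$ and the $N_k$ are independent Poisson processes. At a stopping time, their unused parts are again such processes, independent of the past. In the deterministic model, they differ from $t/\Lambda$ and $t/m_k$ by at most 1.

Let $\Omega_n$ be the event that all these processes stay within $n^{3/5}$ of these linear functions on $[0,2\Lambda n]$. By the exponential maximal inequality, $\mathbb P(\Omega_n^c)\le n^{-3}$ for large $n$. On $\Omega_n$, every service or interarrival time in this range lasts $O(n^{3/5})$. Except in Lemma 5, implied constants and the meaning of "large" depend only on the network.

A state is *closed* if all inner classes are empty and $f$ is not. A closed state $x$ is *regular* if $Q_s\le|x|^{2/3}$ in the Markovian model, or $Q_s\le1$ in the deterministic model. Its *size* is

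$$\|x\|=Q_g+(m_f/\Lambda)Q_f.$$

Start from a regular state of size $n$. The *launch* is the first time at which $f$ is empty. The *cycle* ends at the first time $\sigma$, at least $n$ time units after the launch, at which the state is closed. Call that state $x'$, and put

$$W(n)=\{r:\ n^{1/100}\le G^r\le Gn\}.$$

**Theorem 4.** *The following hold for every regular initial state of sufficiently large size $n$.*

*(a) On $\Omega_n$, we have $\sigma\le2\Lambda n$, the network is never empty during the cycle, $x'$ is regular, and*

$$-n/30\le\Lambda(\|x'\|-n)\le C_1n.$$

*(b) There is an event $\Omega'\subset\Omega_n$ of probability at least $1-p$, certain in the deterministic model, on which*

$$\Lambda(\|x'\|-n)\le-n/500\quad\text{if }\omega_r=1\text{ for all }r\in W(n),$$

$$\Lambda(\|x'\|-n)\ge n/3\quad\text{if }\omega_r=0\text{ for all }r\in W(n).$$

Theorem 4 is proved in Section 5.1. We also need a lemma that applies to every state.

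**Lemma 3.** *For large $n$, the following hold on $\Omega_n$, from any initial state.*

*(a) For $t\le2\Lambda n$, we have $Q_s(t)\le Q_s(0)+O(n^{3/5})$. If also $t\ge2KQ_s(0)+n/2$, then $Q_s(t)=O(n^{3/5})$, and $Q_s(t)\le1$ in the deterministic model.*

*(b) Suppose $2KQ_s(0)+n/2\le t\le3\Lambda n/2$ and there are at most $2n$ jobs at time $t$. Then a closed state occurs in $[t,t+3C_0n]$.*

**Proof.** While $s$ stays nonempty, $S_5$ serves it, apart from at most one service of $v_{d+1}$. Over such an interval of length $L$, the change in $Q_s$ is at most

$$L/m_f-L/K+O(n^{3/5})\le-L/(2K)+O(n^{3/5}).$$

This gives the first two bounds in (a), and shows that $s$ is empty at some time before $2KQ_s(0)+n/2$. In the deterministic model, arrivals to $s$ are at least $m_f>K+\nu_{d+1}$ apart. So once $s$ is empty, it never again holds two jobs.

For (b), put $L=3C_0n$ and suppose that no state in $[t,t+L]$ is closed. If the inner classes are empty at time $t$, then so is $f$, and a job enters $h$ within time $O(n^{3/5})$. From then on some inner class is nonempty, since the last inner job to leave would create a closed state. Thus some server is working on an inner class or on $s$. Counting the available work, and using (a), we get

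$$L\le C_0(2n+L/\Lambda)+KL/m_f+o(n)\le2C_0n+L/50+o(n),$$

a contradiction. □

**Proof of Theorem 3.** (a) Put $V(x)=\|x\|$ if $x$ is regular, and $V(x)=3|x|$ otherwise. Then $|x|/2\le V(x)\le3|x|$ for large $|x|$.

Suppose first that $x$ is not regular and $n=|x|$ is large. Run the network until the first closed state at or after time $3Kn$. On $\Omega_n$, Lemma 3 shows that it occurs by time $3(K+C_0)n$, and that it has at most $2n$ jobs. It is either regular or has only $O(n^{9/10})$ jobs. In both cases, $V$ has dropped to at most $2n=\frac23V(x)$.

Suppose next that $x$ is regular, of large size $n$, and run one cycle. By Theorem 4, the size decreases in the deterministic model. In the Markovian model,

$$\mathbb E[\Lambda(\|x'\|-n);\Omega_n]\le-(1-p)n/500+pC_1n\le-n/1000.$$

In the deterministic model, use these steps whenever $V$ is large, and otherwise wait one time unit. Then $V$ is bounded at the sampled times. The gaps between these times are bounded above and below, so the number of jobs is bounded at all times.

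In the Markovian model, truncate each step at time $2\Lambda n$. At the end of a step, $V\le3(|x|+A(2\Lambda n))$. By the Cauchy–Schwarz inequality, $\Omega_n^c$ contributes $o(1)$ to its expectation. Thus, outside a finite set of states, a step lasts at most $2\Lambda V(x)$ and multiplies the expectation of $V$ by at most a fixed factor less than 1.

Summing a geometric series shows that this finite set is reached in finite mean time from every state. Each state has finitely many successors and leads to the empty state. Hence the empty state is positive recurrent.

(b) Let $x(n)$ be the regular state with $n$ jobs in $g$, one job in service in $f$, and no others. In the deterministic model, start from $x(n)$ with $n$ large. By Theorem 4, every cycle multiplies the size by at least $1+1/(3\Lambda)$, so the network is unstable.

For the Markovian model we prove a statement that will also give (c). Let $n_1$ be a large integer, and let $n_2\le\infty$. Suppose the output is 0 on $W(n)$ for all $n\in[n_1,n_2]$. We claim that, starting from $x(2n_1)$,

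$$\mathbb P(\text{the network empties before it ever holds more than }n_2\text{ jobs})\le1/2.\tag{6}$$

Run successive cycles, stopping if the size exceeds $n_2$. Also stop, and declare failure, if the size falls below $n_1$ or the event $\Omega_n$ of the current cycle fails. Let $F$ be the reciprocal of the current size, replaced by $1/n_1$ upon failure. By Theorem 4, a cycle from size $n\in[n_1,n_2]$ leads to an expected value of $F$ of at most

$$\frac1n\left(\frac{1-p}{1+1/(3\Lambda)}+\frac p{1-1/(30\Lambda)}\right)+n^{-3}\le\frac1n\Big(1-\frac1{5\Lambda}\Big)+n^{-3}\le\frac1n.$$

So $F$ is a nonnegative supermartingale starting below $1/(2n_1)$, and failure has probability at most $1/2$. The network cannot empty in a cycle without failure. This proves (6).

Take $n_2=\infty$. Since $x(2n_1)$ can be reached from the empty state, (6) shows that the empty state is transient. Every state leads to it, so every state is transient. Finite sets are therefore visited finitely often, and the number of jobs tends to infinity.

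(c) For large $r$ as in the hypothesis, (6) applies with $n_1=G^{100r}$ and $n_2=G^{2^{r^2}-1}$. Every possible jump of the chain has probability at least some fixed $\alpha>0$. There is a path of $2n_1+O(1)$ jumps from the empty state to $x(2n_1)$ that does not return to the empty state. Clearing $n_2$ jobs through $s$ takes mean time at least $Kn_2$.

Hence the mean return time to the empty state is at least $\frac12\alpha^{2n_1+O(1)}Kn_2$. This bound tends to infinity with $r$, so the mean return time is infinite. □

### 5.1. Proof of Theorem 4

Fix a regular initial state of large size $n$. All pathwise estimates below are made on $\Omega_n$.

#### 5.1.1. The launch

Before the launch, $S_1$ begins no service in $g$. So at most one job enters the inner classes, namely a job that was in service in $g$ at time 0. Call it the *stray job*. It can exist only under the nonpreemptive discipline.

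The launch therefore occurs at time $m_fQ_f(0)+o(n)\le\Lambda n+o(n)$. At that time $g$ holds $B=n+o(n)$ jobs. Let $\tau$ be the total remaining service requirement of the jobs then in $s$. Lemma 3(a) gives

$$\tau=O(n^{2/3}).\tag{7}$$

By Lemma 3(b), the time $L$ from the launch to the end of the cycle satisfies

$$n\le L\le(1+3C_0)n.\tag{8}$$

*From now on, time and the processes $A,N_k,T_k,D_k$ are counted from the launch.*

Let $\Omega'$ be the intersection of $\Omega_n$ with the following four events.

- (E1) Class $h'$ is empty at the launch.
- (E2) A job enters $h$ before any inner service is completed. Class $h$ then stays nonempty until all $B$ jobs of the batch have left it.
- (E3) $|N_k(t)-t/m_k|\le\varphi(t)$ for all $t\ge0$, for $k=g$ and for every inner $k$.
- (E4) $\tau\ge\tau_1$.

**Lemma 4.** *The event $\Omega'$ is certain in the deterministic model, and has probability at least $1-p$ in the Markovian model. On $\Omega'$ we have $D_g(n)\ge B$, and no job enters $f$ during $[0,t_*]$, where $t_*=m_hn/2$.*

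**Proof.** Suppose that (E1) and the first part of (E2) hold. As long as $h$ stays nonempty, $S_2$ does not serve $h'$. So $f$ stays empty, and $S_1$ serves the batch without interruption. On $\Omega'$, the batch thus leaves $g$ by time $m_gB+o(n)<n$, and occupies $h$ until at least time $m_hB-o(n)>t_*$. This proves the last sentence of the lemma.

In the deterministic model, no class $f$ service ends in less than $m_f$ time units after the stray job leaves $g$. The stray job is delayed by at most one job of class $s$, so it reaches $f$ within time $C_0+K<m_f$. All inner classes are therefore empty at the launch. Now (E2) follows from $m_g<m_h$, and (E3) from $\beta\ge1$. A job enters $s$ at the launch, so $\tau\ge K\ge\tau_1$.

In the Markovian model, (E1) can fail only if the stray job enters $h'$ and a class $f$ service ends before its own service there does. This has probability at most $m_{h'}/m_f\le p/6$.

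The first part of (E2) fails with probability at most $m_g\sum_{k\text{ inner}}m_k^{-1}=p/6$. After that, until $h$ empties or the whole batch has entered it, $Q_h$ is a birth and death process with rates $1/m_g$ and $1/m_h$. It reaches zero with probability at most $m_g/m_h\le p/6$.

The event (E3) fails with probability at most $p/6$, by the choice of $\beta$. The event (E4) fails with probability at most $\tau_1/K=p/6$. Finally, $\mathbb P(\Omega_n^c)\le p/6$ for large $n$. □

#### 5.1.2. Dynamics in the subnetwork

For $1\le j\le d+1$, put

$$Y_j(t)=2\big(t-T_{v_j}(t)\big),$$

and define $X$ from $Y_1,\dots,Y_d$ by (1). Let $P(t)$ be the time in $[0,t]$ devoted to jobs that entered $s$ after the launch.

**Lemma 5.** *There is a constant $C_2$, computable from $R$ and $z$, such that the following hold on $\Omega'$.*

*(a) For $t\le n/2$ and $i\le d$, we have $X_i(t)\ge-C_2(\varphi(t)+P(t))$. If $S_{4i}$ is not serving $v_i$ at time $t$, then also $X_i(t)\le C_2(\varphi(t)+P(t))$.*

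*(b) $T_e(t_*)\ge Y_\star(t_*)/2-\tau-C_2\varphi(t_*)$.*

**Proof.** In this proof, $O(\varphi)$ denotes a quantity bounded by a constant times $\varphi(t)$. Each constant arises by finitely many arithmetic operations from $R$, $z$, $m_g$ and the inner service times. None depends on $\beta$, $K$, $m_f$ or $\Lambda$.

The inner classes contain at most one job at the launch. By (E3), $m_kD_k(t)=T_k(t)+O(\varphi)$ for $k=g$ and for inner $k$. Also, a single service in such a class occupies $O(\varphi)$ of $[0,t]$. We use the following observation repeatedly.

($*$) *If an inner class $k$ has received at least $(t'-a)/m_k$ jobs by each time $t'\le t$, where $a\ge0$, then its server idles for at most $a+O(\varphi)$ during $[0,t]$.*

Indeed, the class is empty at any idle time $t'$, so $T_k(t')\ge t'-a-O(\varphi)$.

*Step 1: every class $w_{ji}$ holds $O(\varphi)$ jobs.* We use induction on $i$. In any interval $(t',t]$, at most $(t-t')/\nu_j+O(\varphi)$ jobs leave $v_j$. By induction, the same bound holds for the arrivals to $w_{ji}$, because only classes $w_{ji'}$ with $i'<i$ lie in between. Weighted by mean service times, the arrivals to the $w$-classes of $S_{3i}$ total at most

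$$(t-t')\sum_{j\ne i}R_{ij}/\kappa_i+O(\varphi)\le t-t'+O(\varphi).$$

Take $t'$ to be the start of the current period in which these classes are not all empty. They hold $O(1)$ jobs at time $t'$. During $(t',t]$ they receive all the effort of $S_{3i}$, apart from at most one service of $u_i$. The claim follows.

*Step 2: the queues $v_i$.* We show by induction on $i\le d+1$ that block $i$ has received at least $t/(2\nu_{i-1})-O(\varphi)$ jobs by time $t\le n/2$. For $i=1$, (E2) and (E3) give

$$D_h(t)\ge\min\big(B,\ t/m_h-O(\varphi)\big)\ge t-O(\varphi).$$

Assume the claim for some $i\le d$. Since $m_{u_i}=2\nu_{i-1}$, observation ($*$) shows that $S_{3i}$ idles for $O(\varphi)$. By Step 1, it spends $(R_{ij}/\kappa_i)T_{v_j}(t)+O(\varphi)$ on $w_{ji}$. Hence, with $j$ ranging up to $d+1$,

$$\nu_iD_{u_i}(t)=\kappa_it-\sum_{j\ne i}R_{ij}T_{v_j}(t)+O(\varphi)=\frac t2+\frac12\sum_{j\ne i}R_{ij}Y_j(t)+O(\varphi).$$

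Subtracting $\nu_iD_{v_i}(t)=t-Y_i(t)/2+O(\varphi)$ gives

$$2\nu_iQ_{v_i}(t)=-t+\sum_{j=1}^{d+1}R_{ij}Y_j(t)+O(\varphi).\tag{9}$$

Suppose $S_{4i}$ is not serving $v_i$. Then either $v_i$ is empty, or the server is finishing a class $e$ service begun when $v_i$ was empty. During one such service, $O(\varphi)$ jobs arrive at $v_i$. Thus

$$Q_{v_i}(t)=O(\varphi)\quad\text{whenever }S_{4i}\text{ is not serving }v_i.\tag{10}$$

The function $Y_i$ increases only at such times, and all $R_{ij}$ are nonnegative. So (9) and (10) give $Y_i(t)\le t+O(\varphi)$ for all $t\le n/2$. Therefore $D_{v_i}(t)\ge t/(2\nu_i)-O(\varphi)$. By Step 1, the claim holds for $i+1$.

*Step 3: the initial interruption.* By Step 2 and ($*$), the server $S_5$ idles for $O(\varphi)$. The jobs in $s$ at the launch are served without interruption, after a delay of at most one service of $v_{d+1}$. Hence

$$Y_{d+1}(t)=2\min(t,\tau)+2P(t)+O(\varphi).\tag{11}$$

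Substituting in (9) gives

$$X_i(t)=2\nu_iQ_{v_i}(t)-(1+z_i)P(t)+O(\varphi).$$

Together with (10), this proves (a).

For $t\le t_*$ we have $P(t)=0$, by Lemma 4. By (11) and Step 1, class $e$ has then received at least $(t-\tau)/m_e-O(\varphi)$ jobs. By ($*$), the server $S_{4\star}$ idles for at most $\tau+O(\varphi)$. Its idle time and $T_e$ add up to $Y_\star/2$, which proves (b). □

Let $H$ be the smaller of $n/2$ and the first time at which $D_f\ge n^{0.7}$. On $\Omega'$ we have $H\ge t_*$.

**Corollary 1.** *On $\Omega'$, the function $(Y_1,\dots,Y_d)$ is an approximate solution on $[0,H]$.*

**Proof.** By (E4), $C_2\varphi\le E/2$. The function $P$ vanishes on $[0,t_*]$. On $[t_*,H]$ we have $P=O(n^{0.7})$, whereas $E\ge t_*^{3/4}$. Thus $C_2P\le E/2$ for large $n$. Lemma 5(a) now gives both conditions of Definition 2. □

#### 5.1.3. Dynamics in the main network

Let $J=L-T_f(L)$ be the time after the launch that $S_1$ does not spend on $f$. At the end of the cycle the inner classes are empty, so

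$$Q_g=n+L/\Lambda-D_g(L)+o(n),\qquad Q_f=D_g(L)-(L-J)/m_f+o(n).$$

Since $\Lambda-m_f=1/100$, we obtain

$$\Lambda(\|x'\|-n)=J-D_g(L)/100+o(n).\tag{12}$$

By (8), we have $\sigma\le2\Lambda n$ and

$$0\le J\le(C_1-1)n,\qquad D_g(L)\le2n,\qquad D_f(L)\le\gamma n/100+o(n).\tag{13}$$

With (12), these give the inequalities in Theorem 4(a). The last bound in (13) shows that most of the batch is still present at the end of the cycle, so the network never empties. The state $x'$ is regular by Lemma 3(a). This proves part (a).

**Lemma 6.** *On $\Omega'$, if $\omega_r=0$ for all $r\in W(n)$, then $J\ge n/2-o(n)$.*

**Proof.** Apply (2), using Corollary 1. Every term of the sum has $G^r<n^{1/100}$. By (7),

$$Y_\star(H)=O(n^{2/3+1/100})=o(n^{0.7}).$$

Since $T_e\le Y_\star/2$, and $h'$ and $f$ are empty at the launch, we get $D_f(H)\le D_e(H)=o(n^{0.7})$. Hence $H=n/2$ and $T_f(n/2)=o(n)$. □

**Lemma 7.** *On $\Omega'$, if $\omega_r=1$ for all $r\in W(n)$, then $J\le6n/1000$.*

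**Proof.** Let $r$ be the largest multiple of 5 with $\tau G^{r+1}\le t_*$. By (7), it exists and belongs to $W(n)$. Applying (3) on $[0,t_*]$ gives $Y_\star(t_*)\ge t_*/(2G^6)$. By Lemma 5(b),

$$D_e(t_*)\ge\frac{m_hn}{8G^6m_e}-o(n)\ge\gamma n.$$

By (13), fewer than $\gamma n$ jobs leave $f$ by time $L$. So throughout $[t_*,L]$, at least one of $h'$ and $f$ is nonempty. In this interval, $S_1$ can therefore idle only while $S_2$ is busy.

By (13), during $[0,L]$ the server $S_2$ is busy for at most $4m_hn+o(n)$, and $S_1$ spends at most $2m_gn+o(n)$ on $g$. Thus

$$J\le t_*+4m_hn+2m_gn+o(n)\le6m_hn.\qquad\square$$

On $\Omega'$ we have $n-o(n)\le D_g(L)\le2n$, by Lemma 4 and (13). Substituting Lemmas 6 and 7 in (12) proves Theorem 4(b). □

### 5.2. Load factors

Since $m_g<1/100$,

$$\rho_{S_1}=\frac{m_f+m_g}{m_f+1/100}<1.$$

The load factors of all other servers add up to $(C_0+K)/\Lambda<1/100$. Every network produced by the reduction therefore satisfies the load condition in Theorem 1.

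## 6. Conclusion

Stability under static buffer priorities is undecidable in the standard multiclass model, even for one fixed re-entrant line. This holds for exponential and for deterministic primitives, with or without preemption.

Our line is large, and it would be interesting to know how few servers suffice. The construction uses priorities throughout, so it leaves open the question for FIFO networks raised in [8, 9]. It also uses the effect of a single job to restart the computation. For this reason it does not settle whether stability of fluid models, or positive recurrence of reflected Brownian motion [10], is decidable.
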